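\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\tu}{\tilde u}
\newcommand{\tf}{\tilde f}
\newcommand{\tP}{\tilde\Phi}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The Dini condition, energy decay and scattering\\ for wave equations with nonlinear damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the damped wave equation
\[ u_{tt}-\Delta u+|u_t|^{\frac{2}{n-1}}\mu(|u_t|)\,u_t=0 \]
in $\R^n$, or outside an arbitrary obstacle, for every $n\ge2$. Here $\mu$ is non-decreasing. We prove that every finite energy solution, of any size, is asymptotic to a free wave, and that the energy of all solutions tends to zero if and only if $\int_0^1\mu(s)s^{-1}ds=\infty$. For the damping $|u_t|^{p-1}u_t$, the energy of all solutions tends to zero exactly when $p\le 1+2/(n-1)$. This closes the gap left by Mochizuki and Motai in 1995. The results extend to damping terms that are not monotone, depend measurably on $(t,x)$ and decay at infinity.
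\end{abstract}

\section{Introduction}

In \cite{MM}, Mochizuki and Motai asked when the energy of the solutions to
\begin{equation}\label{power}
u_{tt}-\Delta u+|u_t|^{p-1}u_t=0,\qquad u(0,x)=\phi(x),\qquad u_t(0,x)=\psi(x),
\end{equation}
in $\R^n$ tends to zero. This problem is globally solvable for large data and every $p>1$ (see \cite{LS}). They proved logarithmic decay for exponents up to the Fujita exponent $1+2/n$, and they found solutions with positive limiting energy for $p>1+2/(n-1)$. Polynomial decay was obtained in \cite{TY} for $n\ge3$ and $p\le (n+2)/(n+1)$; for exterior domains see \cite{D}. Above $1+2/(n-1)$, solutions are known to be asymptotically free under additional restrictions (see \cite{MM,Ma}). Between the two exponents, the published results known to us concern small regular data in low dimensions, for instance $n=2$, $p=3$ in \cite{KMS}. To our knowledge, the threshold for general data and dimension has not been determined.

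A threshold can be located more precisely than by an exponent. Ebert, Girardi and Reissig \cite{EGR} considered $u_{tt}-\Delta u+u_t=|u|^{1+2/n}\mu(|u|)$ with a modulus of continuity $\mu$. They showed for $n=1,2$ that the Dini condition
\begin{equation}\label{dini}
\int_0^1\frac{\mu(s)}{s}\,ds<\infty
\end{equation}
separates global existence of small solutions from blow-up. This was extended to $n\le4$ in \cite{TD}. For undamped waves, criteria of the same type were found in \cite{CP,Sh} for sources depending on $u_t$, and in \cite{WZ} for sources depending on $u$. In all of these papers the existence part is a small data result in low dimensions.
\smallskip

\emph{We show that for a nonlinear damping the Dini condition is the exact threshold between decay and persistence of the energy, in every dimension $n\ge2$ and with no restriction on the size of the data. On both sides of the threshold, every solution scatters.}
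\smallskip

Let $n\ge2$, and let $\Omega\subset\R^n$ be a connected open set with compact complement. The complement may be empty, irregular or trapping. We consider
\begin{equation}\label{CP}
u_{tt}-\Delta u+g(t,x,u_t)=0\ \text{ in }(0,\infty)\times\Omega,\qquad u|_{\partial\Omega}=0,\qquad (u,u_t)|_{t=0}=(\phi,\psi).
\end{equation}
The Borel function $g$ is assumed to satisfy
\begin{equation}\label{Hg}
g(t,x,v)\,v\ge0,\qquad C^{-1}b(t,x)h(|v|)\le|g(t,x,v)|\le C\,b(t,x)h(|v|).
\end{equation}
Here $h:[0,\infty)\to[0,\infty)$ is non-decreasing, and $h(s)\le Cs$ for $s\le1$. The weight is $b(t,x)=\beta(|x|+\kappa t)$, where $\kappa\in\{0,1\}$ and, for some $\delta\in[0,n)$,
\begin{equation}\label{Hb}
0<\beta(s')\le\beta(s)\le C\Big(\frac{1+s'}{1+s}\Big)^{\delta}\beta(s')\qquad\text{for }0\le s\le s'.
\end{equation}
We write
\[ m=\frac{n-1}{2},\qquad r=|x|,\qquad \omega=\frac xr,\qquad \partial u=(u_t,\nabla u),\qquad E[u](t)=\tfrac12\|\partial u(t)\|^2, \]
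where $\|\cdot\|$ is the $L^2$ norm. The decisive quantity is
\begin{equation}\label{I}
I=\int_1^\infty\beta(t)\,t^{m}\,h(t^{-m})\,dt.
\end{equation}
In the model case $\beta\equiv1$, $h(s)=s^{1+2/(n-1)}\mu(s)$, the condition $I<\infty$ is \eqref{dini}.

\begin{defn}
An \emph{energy solution} of \eqref{CP} is a function
\[ u\in C([0,\infty),H^1_0(\Omega))\cap C^1([0,\infty),L^2(\Omega)) \]
with the given data, such that $g(t,x,u_t)u_t\in L^1((0,T)\times\Omega)$ for every $T$, and such that the equation holds weakly when tested with functions in $H^1_0(\Omega)\cap L^\infty(\Omega)$.
\end{defn}

The following results apply to every energy solution. Uniqueness is not needed.

\begin{thm}\label{T1}
Let $u$ be an energy solution of \eqref{CP}. Then there is $\Phi\in L^2(\R\times\Sp)$, the radiation field of $u$, such that
\begin{equation}\label{rad}
\lim_{t\to\infty}\big\|\partial u(t)-r^{-m}\Phi(t-r,\omega)\,(1,-\omega)\big\|_{L^2(\Omega)}=0.
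\end{equation}
In particular $E[u](t)\to\|\Phi\|^2$, and there is a finite energy solution $w$ of $w_{tt}-\Delta w=0$ in $\R^n$ with $\|\partial(u-w)(t)\|_{L^2(\Omega)}\to0$.
\end{thm}

\begin{rem}
No upper bound is imposed on the growth of $h$ at infinity. Thus Theorem \ref{T1} covers \eqref{power} for every $p\ge1$, including the energy supercritical powers. For $g=0$ it reduces to the classical result of Wilcox \cite{W}. Radiation fields go back to Friedlander \cite{F}.
\end{rem}

\begin{thm}\label{T2}
If $I=\infty$, then $E[u](t)\to0$ as $t\to\infty$ for every energy solution of \eqref{CP}.
\end{thm}

\begin{ex}\label{ex1}
We have $I=\infty$ in the following cases.
\begin{enumerate}
\item $g=|v|^{p-1}v$ with $1\le p\le1+2/(n-1)$.
\item $g=a(t,x)|v|^{p-1}v$ with $p\ge1$, where $a$ is comparable to $(1+|x|)^{-\delta}$ or to $(1+t+|x|)^{-\delta}$, and $\delta+m(p-1)\le1$.
\item $g=|v|^{2/(n-1)}\mu(|v|)v$, where $\mu$ is non-decreasing, $\mu(s)=(\log\frac1s)^{-1}(\log\log\frac1s)^{-\alpha}$ near $0$, and $\alpha\le1$.
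\end{enumerate}
\end{ex}

The divergence of $I$ is also necessary for this conclusion.

\begin{thm}\label{T3}
Let $I<\infty$.
\begin{enumerate}
\item[(i)] For all $E_0>0$ and $\varepsilon>0$ there are data in $C_c^\infty(\Omega)$ such that every energy solution with these data satisfies $|E[u](t)-E_0|\le\varepsilon$ for all $t\ge0$.
\item[(ii)] Let $\beta\equiv1$ and $(\phi,\psi)\in H^1_0(\Omega)\times L^2(\Omega)$. Let $\Phi^0$ be the radiation field of the undamped solution with these data, and let $\Phi^\varepsilon$ be that of an energy solution with data $\varepsilon(\phi,\psi)$. Then $\varepsilon^{-1}\Phi^\varepsilon\to\Phi^0$ in $L^2$ as $\varepsilon\to0$. So all sufficiently small multiples of a nonzero datum keep almost all of their energy.
\end{enumerate}
\end{thm}

\begin{ex}
We have $I<\infty$ in the three cases of Example \ref{ex1} if, respectively, $p>1+2/(n-1)$, $\delta+m(p-1)>1$, and $\alpha>1$. For a linear damping, $I<\infty$ means that $\beta$ is integrable, in agreement with the logarithmic thresholds of \cite{MN}.
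\end{ex}

The dissipation controls only $u_t$, whereas the multipliers that describe propagation contain $\nabla u$. We overcome this in two steps. First, the dissipation bounds the transfer of energy to high and to low frequencies. Second, on a fixed band of frequencies the equation expresses $\nabla u$ through local averages of $u_t$ and of the damping term. The first step is suggested by the convergence of correlations for odd contraction semigroups \cite{BBR}, with an elementary inequality in place of contractivity. We also use Morawetz's dilation multiplier \cite{Mo}. The proof of Theorem \ref{T3} follows the idea in \cite{MM} of comparing $u$ with a free wave. The method gives no rate of decay.

\begin{rem}
Suppose that the sign in \eqref{Hg} is reversed and that $I=\infty$, as for $u_{tt}-\Delta u=|u_t|^{p-1}u_t$ with $1\le p\le1+2/(n-1)$. Then every nonzero global energy solution satisfies $E[u](t)\to\infty$. Indeed, the energy is non-decreasing by Lemma \ref{L1} below. If it were bounded, Proposition \ref{P} would force it to tend to zero.
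\end{rem}

\section{Scattering of large data solutions}

Theorems \ref{T1} and \ref{T2} follow from a statement in which the sign of the nonlinearity plays no role.

\begin{prop}\label{P}
Let $u\in C([0,\infty),H^1_0(\Omega))\cap C^1([0,\infty),L^2(\Omega))$ solve $u_{tt}-\Delta u=f$ weakly, and put $v=u_t$. Assume that
\[ |f|\le C\,b\,h(|v|),\qquad \cD:=b\,h(|v|)\,|v|\in L^1((0,\infty)\times\Omega). \]
Then \eqref{rad} holds for some $\Phi\in L^2(\R\times\Sp)$. If $I=\infty$, then $\Phi=0$.
\end{prop}

Functions on $\Omega$ are extended by zero, and constants may depend on $u$. Fix $R_0>1$ with $\R^n\setminus\Omega\subset\{r<R_0-1\}$. Let $A=-\Delta$ with Dirichlet conditions, and let $P_s=e^{-sA}$. The kernel of $P_s$ satisfies $0\le p_s(x,y)\le\Gamma_s(x-y)$, where $\Gamma_s$ is the Gauss kernel. Put
\[ D(T)=\int_T^\infty\!\!\int\cD\,dx\,dt, \]
so that $D(T)\to0$ as $T\to\infty$.

Since $h$ is non-decreasing,
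\begin{equation}\label{key}
h(a)\,c\le h(a)\,a+h(c)\,c\qquad\text{for all }a,c\ge0.
\end{equation}
Hence, for any two space-time points $X$ and $Y$,
\begin{equation}\label{two}
|f(X)|\,|v(Y)|\le C\,\cD(X)+C\,\frac{b(X)}{b(Y)}\,\cD(Y).
\end{equation}
Separating the sets $|v|>1$ and $|v|\le1$, we also have
\begin{equation}\label{split}
f=f_1+f_2,\qquad |f_1|+|f_2|^2\le C\,\cD.
\end{equation}
For $s>0$ the operator $P_s$ maps $L^1$ to $L^2$. Therefore
\begin{equation}\label{smallf}
\int_t^{t+1}\|P_sf(\tau)\|\,d\tau\to0\qquad\text{as }t\to\infty.
\end{equation}

\begin{lem}\label{L1}
For all $s\ge0$ and $t_1<t_2$,
\[ E[P_su](t_2)-E[P_su](t_1)=\int_{t_1}^{t_2}\!\!\int f\,P_{2s}v\,dx\,dt,\qquad \int|f\,P_sv|\,dx\le C\int\cD\,dx, \]
with $C$ independent of $s$ and $t$. Here it suffices that $\cD$ be integrable on bounded time intervals.
\end{lem}

\begin{proof}
By \eqref{two},
\begin{equation}\label{dom}
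|f\,P_sv|\le C\,\cD+C\,b\;\Gamma_s*(\cD/b).
\end{equation}
The last term has integral $C\int(\Gamma_s*b)\,\cD/b\,dx$. This is at most $C\int\cD\,dx$ by Lemma \ref{A1}(ii) in the Appendix.

For $s>0$, the function $P_su$ solves the wave equation with source $P_sf\in L^1_{\rm loc}([0,\infty),L^2)$, so the identity is classical. The operators $F\mapsto b\,\Gamma_s*(F/b)$ are uniformly bounded on $L^1((t_1,t_2)\times\R^n)$. As $s\to0$ they converge to the identity on functions of bounded support, hence on all of $L^1$. So the right side of \eqref{dom} converges in $L^1$. Also $P_sv\to v$ in $L^2$. The generalized dominated convergence theorem now gives the identity for $s=0$.
\end{proof}

In particular, $E[u]$ is bounded. We next approximate $u$, uniformly for large times, by a wave with frequencies in a fixed band. For $0<\sigma<1$ and $0\le\theta\in C_c^\infty(0,1)$ with $\int\theta=1$, define $K=P_\sigma-P_{1/\sigma}$ and
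\[ \tu(t)=\int\theta(\tau)Ku(t+\tau)\,d\tau,\qquad \tf(t)=\int\theta(\tau)Kf(t+\tau)\,d\tau. \]
Then $\tu_{tt}+A\tu=\tf$. We shall use the local average
\[ \cG F(t,x)=\int_t^{t+1}\!\!\int e^{-|x-y|}\,|F(\tau,y)|\,dy\,d\tau. \]

\begin{lem}\label{L2}
For every $\varepsilon>0$ we can choose $\sigma$ and $\theta$ so that
\begin{equation}\label{approx}
\limsup_{t\to\infty}\|\partial(u-\tu)(t)\|\le\varepsilon.
\end{equation}
For any choice of $\sigma$ and $\theta$ the following hold, with constants depending on this choice.
\begin{enumerate}
\item[(a)] For each integer $k\ge0$, the norms $\|A^k\tu(t)\|$ and $\|A^k\tu_t(t)\|$ are bounded. In particular, $\tu(t)$ and $\tu_t(t)$ are bounded in $H^2(\{r>R_0\})$.
\item[(b)] $|\tf|\le C\,\cG f$ and $|\tu_t|\le C\,\cG v$.
\item[(c)] Put $N=|\tu|+|\tu_t|+\one_{r>R_0}|\nabla\tu|$. For every rotation $\cR$ and every $T\ge0$,
\[ \int_T^\infty\!\!\int|\tf(t,x)|\,N(t,\cR x)\,dx\,dt\le C\,D(T). \]
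\end{enumerate}
\end{lem}

\begin{proof}
The operator $(1-K)^2$ is a linear combination of operators $P_s$, $s\ge0$, whose coefficients have absolute sum at most $9$. So Lemma \ref{L1} gives
\[ E[(1-K)u](t)\le E[(1-K)u](T)+C\,D(T)\qquad\text{for }t\ge T, \]
with $C$ independent of $\sigma$. Choose $T$ so that the last term is small. For this $T$, the first term on the right tends to zero as $\sigma\to0$, by the spectral theorem and because $A$ is injective. Fix $\sigma$ accordingly. The equation for $Ku$ gives, for $0<\tau<1$,
\[ \|\partial Ku(t+\tau)-\partial Ku(t)\|\le C_\sigma\tau+\int_t^{t+1}\|Kf\|\,dt'. \]
By \eqref{smallf}, we obtain \eqref{approx} if $\theta$ is supported close enough to $0$.

The operators $A^{j/2}K$ are bounded for all $j\ge-1$. Together with the bound on $E[u]$ and interior elliptic regularity, this proves (a).

For $\sigma\le s\le1/\sigma$ we have $p_s(x,y)\le Ce^{-|x-y|}$, which proves (b). For $|x|>R_0$, the same bound holds for $|\nabla_xp_s(x,y)|$ by the interior gradient estimate for the heat equation.

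To prove (c), put $J=\int_\sigma^{1/\sigma}P_s\,ds$. Then $K=AJ$, and the equation gives $Ku=Jf-\partial_tJv$. Hence
\[ \tu(t)=\int\theta(\tau)Jf(t+\tau)\,d\tau+\int\theta'(\tau)Jv(t+\tau)\,d\tau. \]
The kernel bounds now yield $N\le C(\cG f+\cG v)$. By \eqref{split} and Young's convolution inequality,
\[ \int_T^\infty\!\!\int(\cG f)^2\,dx\,dt\le C\big(D(T)+D(T)^2\big)\le C\,D(T). \]
By the Cauchy--Schwarz inequality, this bounds the contribution of $\cG f(t,x)\,\cG f(t,\cR x)$.

The product $\cG f(t,x)\,\cG v(t,\cR x)$ is the integral of
\[ e^{-|x-y|-|\cR x-y'|}\,|f(\tau,y)|\,|v(\tau',y')| \]
over $y,y'\in\R^n$ and $\tau,\tau'\in[t,t+1]$. By Lemma \ref{A1}(i),
\[ \frac{b(\tau,y)}{b(\tau',y')}\le C\,(1+|x-y|+|\cR x-y'|)^\delta. \]
We insert \eqref{two} and integrate in all variables. Each of the two resulting terms is at most $C\,D(T)$.
\end{proof}

From now on $\sigma$ and $\theta$ are fixed, and $e=\frac12|\partial\tu|^2$. By (c), the product $\tf\tu_t$ is integrable. So $E[\tu](t)$ has a limit $\tilde E$ as $t\to\infty$. The energy inequality outside a light cone gives
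\begin{equation}\label{ext}
\sup_{t\ge0}\int_{r>t+R}e\,dx\le\int_{r>R}e(0,x)\,dx+\iint_{r>t+R}|\tf\tu_t|\,dx\,dt\longrightarrow0\quad\text{as }R\to\infty.
\end{equation}

\begin{lem}\label{L3}
As $T\to\infty$, we have $\displaystyle\frac1T\int_0^T\!\!\int_{r<2R_0}e\,dx\,dt\to0$.
\end{lem}

\begin{proof}
The function $Y=(1+A)(\tu+iA^{-1/2}\tu_t)$ is bounded in $L^2$ and solves
\[ Y_t=-iA^{1/2}Y+i(1+A)A^{-1/2}\tf. \]
The norm of the last term is at most $C\int_t^{t+1}\|P_{\sigma/2}f\|\,d\tau$, which tends to zero. So, for every fixed $L$,
\[ \sup_{0\le\tau\le L}\big\|Y(t+\tau)-e^{-i\tau A^{1/2}}Y(t)\big\|\to0\qquad\text{as }t\to\infty. \]
Let $B=\{r<3R_0\}$. The operators $\one_B(1+A)^{-1}$ and $\one_BA^{1/2}(1+A)^{-1}$ are compact, since $H^1_0(\Omega)$ embeds compactly into $L^2(B)$. Applied to $Y$, they give $\one_B\tu$ as a real part and $\one_B\tu_t$ as an imaginary part. We use Lemma \ref{A2} on consecutive intervals of length $L$, and then let $L\to\infty$. This shows that the time averages of $\|\one_B\tu\|^2+\|\one_B\tu_t\|^2$ tend to zero. Finally, integration by parts with a cut-off function and (a) give
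\[ \int_{r<2R_0}|\nabla\tu|^2dx\le C\|\one_B\tu\|\big(\|A\tu\|+\|\tu\|\big)\le C\|\one_B\tu\|. \qedhere \]
\end{proof}

The next lemma says that $\tu$ becomes purely outgoing.

\begin{lem}\label{L4}
As $t\to\infty$,
\begin{equation}\label{out}
\|\nabla\tu+\omega\tu_t\|^2+\int_{r<3t/4}e\,dx\to0,\qquad\text{and hence}\qquad\|\tu_t\|^2\to\tilde E.
\end{equation}
\end{lem}

\begin{proof}
Let $\chi(r)$ be smooth, equal to $0$ for $r\le R_0$ and to $1$ for $r\ge2R_0$. For large $T$ put $V=\chi(r)\min(r,2T)\,\omega$. Integration by parts gives
\[ \frac d{dt}\int\tu_t\,(V\cdot\nabla\tu+m\tu)\,dx=-\int Q\,dx+\int\tf\,(V\cdot\nabla\tu+m\tu)\,dx, \]
where
\[ Q=\tfrac12(\operatorname{div}V-2m)\big(\tu_t^2-|\nabla\tu|^2\big)+\sum_{i,j}\partial_iV_j\,\partial_i\tu\,\partial_j\tu. \]
We have $Q=e$ for $2R_0<r<2T$, and $|Q|\le Ce$ everywhere, uniformly in $T$. By Lemma \ref{L3} and \eqref{ext}, it follows that $T^{-1}\int_0^T\!\int Q\,dx\,dt\to\tilde E$.

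We integrate the identity over $[0,T]$ and divide by $T$. The function $|V|/T$ is bounded, and it tends to zero pointwise. By (c) and dominated convergence, the contributions of $\tf$ and of the time $t=0$ tend to zero. By (a), so does $T^{-1}\int\tu\tu_t\,dx$. Hence
\[ -\frac1T\int\tu_t\,V\cdot\nabla\tu\,dx\,\Big|_{t=T}\to\tilde E. \]
By \eqref{ext}, we may replace $V/T$ here by $\lambda\omega$, where $\lambda=\min(r/T,1)$. Thus the integral of
\[ e+\lambda\,\tu_t\tu_r=(1-\lambda)\,e+\tfrac\lambda2\,|\nabla\tu+\omega\tu_t|^2 \]
at time $T$ tends to zero. This implies \eqref{out}.
\end{proof}

So far the energy is only known to lie within distance $o(t)$ of the light cone. We now show that it stays at bounded distance and at bounded angular frequency. Define
\[ \tP_t(s,\omega)=(t-s)^m\,\tu_t\big(t,(t-s)\omega\big)\quad\text{for }s<t,\qquad \tP_t(s,\omega)=0\quad\text{for }s\ge t. \]
The norm of $\tP_t$ in $L^2(\R\times\Sp)$ is $\|\tu_t(t)\|$.

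For $M>0$, let $\Pi=\exp(M^{-2}\Delta_\omega)$ be the heat operator on $\Sp$. It is self-adjoint with $0\le\Pi\le1$, and it is an average of rotations with respect to a probability measure. On $L^2(\Sp)$ it satisfies
\begin{equation}\label{Pi}
\|\nabla_\omega\Pi F\|\le M\|F\|,\qquad\|(1-\Pi)F\|\le M^{-1}\|\nabla_\omega F\|.
\end{equation}
For $r>R_0$, put $z=r^m\Pi\tu$ and $W=z_t-z_r$. With $c_n=m(m-1)$, the wave equation becomes
\begin{equation}\label{transport}
(\partial_t+\partial_r)W=r^{-2}(\Delta_\omega-c_n)z+r^m\Pi\tf.
\end{equation}
By \eqref{out} and (a), uniformly in $M$,
\begin{equation}\label{W}
\|W-2r^m\Pi\tu_t\|_{L^2(r>t/2;\,dr\,d\omega)}\to0\qquad\text{as }t\to\infty.
\end{equation}

\begin{lem}\label{L5}
For every $\varepsilon'>0$ there are $R$ and $M$ such that
\[ \limsup_{t\to\infty}\big\|\tP_t-\one_{|s|\le R}\,\Pi\tP_t\big\|\le\varepsilon'. \]
\end{lem}

\begin{proof}
Fix $\eta\in(0,1)$, let $T$ be large, and take $M=\eta T$. In this proof, $o(1)$ refers to $T\to\infty$ with $\eta$ fixed, and $C$ is independent of $\eta$ and $T$. Let $\zeta=\zeta_0((t-r)/T)$, where $\zeta_0$ is smooth, $0\le\zeta_0\le1$, $\zeta_0=1$ on $(-\infty,\frac14]$ and $\zeta_0=0$ on $[\frac12,\infty)$.

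We first claim that
\begin{equation}\label{start}
\int\zeta\,|\Pi\tu_t|^2dx\,\Big|_{t=T}=\tilde E+o(1).
\end{equation}
Put $y=(1-\Pi)\tu(T)$. By \eqref{Pi} and \eqref{out},
\[ \|y\|_{L^2(T/3<r<3T)}\le3\eta^{-1}\|r^{-1}\nabla_\omega\tu(T)\|=o(1). \]
Since $y$ is bounded in $H^2(\{r>R_0\})$, integration by parts with a cut-off function gives $\|\nabla y\|_{L^2(T/2<r<2T)}=o(1)$. By \eqref{out}, we have $\|\tu_t+\tu_r\|=o(1)$ at time $T$. Hence $(1-\Pi)\tu_t(T)$ is also $o(1)$ in $L^2(T/2<r<2T)$. The energy in $\{r<3T/4\}$ and in $\{r>2T\}$ is $o(1)$, by \eqref{out} and \eqref{ext}. This proves \eqref{start}.

Next, put $q(t,r)=\int_{\Sp}(|\nabla_\omega z|^2+c_nz^2)\,d\omega$. By \eqref{Pi} and (a),
\begin{equation}\label{q}
\int_{R_0}^\infty|q|\,dr\le C(\eta^2T^2+1).
\end{equation}
Observe that $(\partial_t+\partial_r)\zeta=0$ and that
\[ 2\int_{\Sp}W\,(\Delta_\omega-c_n)z\,d\omega=-(\partial_t-\partial_r)q. \]
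So, multiplying \eqref{transport} by $2\zeta W$, we find for $t\ge T$ that
\begin{multline*}
\frac d{dt}\int\zeta\Big(\int_{\Sp}W^2d\omega+r^{-2}q\Big)dr\\
=2\iint\zeta\,W\,r^m\Pi\tf\,d\omega\,dr+\int q\,(\partial_t-\partial_r)(\zeta r^{-2})\,dr.
\end{multline*}
We have $|W|\le Cr^m\Pi N$, and $\Pi$ is an average of rotations. By (c), the first term on the right therefore has norm at most $C\,D(T)$ in $L^1(T,\infty)$. On the support of $\zeta$ we have $r\ge t/2$, so $|(\partial_t-\partial_r)(\zeta r^{-2})|\le CT^{-1}t^{-2}$. By \eqref{q}, the second term has norm at most $C(\eta^2+T^{-2})$ in $L^1(T,\infty)$. The same bound holds for $\int\zeta r^{-2}|q|\,dr$ at each $t\ge T$.

Hence $\iint\zeta W^2\,d\omega\,dr$ changes by at most $C\eta^2+o(1)$ after time $T$. By \eqref{W} and \eqref{start},
\[ \liminf_{t\to\infty}\big\|\one_{s\le T/2}\,\Pi\tP_t\big\|^2\ge\tilde E-C\eta^2-o(1). \]
Let $R\ge T/2$ and $S=\one_{s\le R}\,\Pi$. This operator is self-adjoint with $0\le S\le1$, so $\|(1-S)F\|^2\le\|F\|^2-\|SF\|^2$. Since $\|\tP_t\|^2\to\tilde E$, we obtain
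\[ \limsup_{t\to\infty}\|(1-S)\tP_t\|^2\le C\eta^2+o(1). \]
Choose first $\eta$ small and then $T$ large. Finally, choose $R$ so large that the region $s<-R$ is negligible, by \eqref{ext}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
Fix $\varepsilon'>0$, and take $R$ and $M$ from Lemma \ref{L5}. Constants may now depend on $R$ and $M$. Put
\[ Z=[-R,R]\times\Sp,\qquad \Sigma(t)=\{x:|r-t|\le R\},\qquad \ell(t)=D(t)-D(t+1). \]
The function $\ell$ is integrable. For large $t$, the shell $\Sigma(t)$ has measure at most $Ct^{2m}$, and $b$ is comparable to $\beta(t)$ on it.

Let $W^t(s,\omega)=W(t,(t-s)\omega)$. By \eqref{W}, we have $W^t-2\Pi\tP_t\to0$ in $L^2(Z)$. Moreover, $W^t$ is bounded in $L^\infty(Z)$. This follows from (a), the Sobolev inequality in the variable $r$, and the boundedness of $\Pi:L^2(\Sp)\to L^\infty(\Sp)$. So, for the functions $W^t$, convergence in $L^1(Z)$ implies convergence in $L^2(Z)$.

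\emph{The case $I<\infty$.} By \eqref{transport}, (a) and (b),
\[ \|\partial_tW^t\|_{L^1(Z)}\le Ct^{-2}+Ct^{-m}\int_{\Sigma(t)}\cG f\,dx. \]
By \eqref{key}, we have $t^{-m}|f|\le C\cD+Cb\,t^{-m}h(t^{-m})$. With Lemma \ref{A1}(i), this gives
\[ \|\partial_tW^t\|_{L^1(Z)}\le Ct^{-2}+C\ell(t)+C\beta(t)\,t^m h(t^{-m}). \]
The right side is integrable. So $W^t$, and therefore $\Pi\tP_t$, converges in $L^2(Z)$. Since $\varepsilon'$ was arbitrary, Lemma \ref{L5} shows that $\tP_t$ is Cauchy in $L^2(\R\times\Sp)$ as $t\to\infty$.

\emph{The case $I=\infty$.} Now $h>0$ on $(0,\infty)$. Let $0<\nu\le1$ and $a=\nu t^{-m}$. By \eqref{key}, we have $|v|\le a+\cD/(b\,h(a))$. Hence (b) and Lemma \ref{A1}(i) give
\[ \|\Pi\tP_t\|_{L^1(Z)}\le Ct^{-m}\int_{\Sigma(t)}\cG v\,dx\le C\nu+\frac{C\,\ell(t)}{\beta(t)\,t^m h(\nu t^{-m})}, \]
with $C$ independent of $\nu$. The denominator is not integrable at infinity, as the substitution $t=\nu^{1/m}\tau$ and the monotonicity of $\beta$ show. The numerator is integrable. So the last quotient has lower limit zero.

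Since $\nu$ is arbitrary, $\Pi\tP_t\to0$ in $L^1(Z)$ along a sequence of times tending to infinity. The same is then true of $W^t$, in $L^1(Z)$ and hence in $L^2(Z)$. Lemma \ref{L5} gives $\tilde E\le\varepsilon'^2$. Thus $\tilde E=0$, and $\tP_t\to0$ as $t\to\infty$.

\emph{Conclusion.} Define $\Phi_t$ from $u$ in the same way as $\tP_t$ was defined from $\tu$. By \eqref{approx},
\[ \limsup_{t\to\infty}\|\Phi_t-\tP_t\|\le\varepsilon, \]
where $\varepsilon$ is arbitrary. So $\Phi_t$ converges in $L^2$ to some $\Phi$, and $\Phi=0$ if $I=\infty$. In the same way, \eqref{approx} and \eqref{out} give $\|\nabla u+\omega u_t\|\to0$. These two facts are \eqref{rad}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Put $f=-g(t,x,u_t)$. Lemma \ref{L1} with $s=0$ gives
\[ E[u](t)+\int_0^t\!\!\int g(\tau,x,u_t)\,u_t\,dx\,d\tau=E[u](0). \]
By \eqref{Hg}, the function $\cD$ is therefore integrable, and Proposition \ref{P} applies. The free wave $w$ is provided by Lemma \ref{A3}.
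\end{proof}

\section{Non-decay result via comparison with outgoing waves}

Let $u$ be an energy solution. Let $w$ be a finite energy solution on $[t_1,t_2]$ of $w_{tt}+Aw=k$, where $k\in L^1((t_1,t_2),L^2)$ and $w_t$ is bounded. The energy identity for $u-w$ reads
\[ \frac d{dt}E[u-w]=-\int g(t,x,u_t)(u_t-w_t)\,dx-\int k\,(u_t-w_t)\,dx. \]
It follows by regularizing with $P_s$, using Lemma \ref{L1} and \eqref{split}. The function $-g(t,x,u_t)(u_t-w_t)$ can be positive only where $|u_t|<|w_t|$. There it is at most $Cb\,h(|w_t|)|w_t|$. Consequently,
\begin{equation}\label{comp}
\sup_{[t_1,t_2]}\|\partial(u-w)\|\le\|\partial(u-w)(t_1)\|+2\int_{t_1}^{t_2}\|k\|\,dt+C\,H^{1/2},
\end{equation}
where $H=\int_{t_1}^{t_2}\!\int b\,h(|w_t|)\,|w_t|\,dx\,dt$. We apply this to the outgoing waves $w^\Psi$ of Lemma \ref{A3}.

\begin{proof}[Proof of Theorem \ref{T3}]
(i) Choose $\Psi\in C_c^\infty(\R\times\Sp)$ with $\|\partial_s\Psi\|^2=E_0$. For large $R$, put $w(t,x)=w^\Psi(t+R,x)$, and let $u$ have the same data as $w$. These data belong to $C_c^\infty(\Omega)$. By Lemma \ref{A3},
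\[ \int_0^\infty\|k\|\,dt=O(R^{-1}),\qquad E[w](t)=E_0+O(R^{-1})\quad\text{uniformly in }t\ge0. \]
The function $w_t(t)$ is supported in a shell of bounded width around $r=t+R$, and $|w_t|\le C_1(t+R)^{-m}$. Hence
\[ H\le C\int_R^\infty\beta(\tau)\,\tau^m h(C_1\tau^{-m})\,d\tau. \]
By the substitution $\tau=C_1^{1/m}t$ and \eqref{Hb}, this is bounded by a multiple of a tail of the convergent integral $I$. So the right side of \eqref{comp}, taken over $[0,\infty)$, tends to zero as $R\to\infty$. This proves (i).

(ii) Since $h$ is non-decreasing and $I<\infty$, we have $h(a)\le Ca^{1+1/m}$ for small $a$. Let $u^0$ be the undamped solution, let $u^\varepsilon$ be the energy solution with data $\varepsilon(\phi,\psi)$, and fix $\eta>0$. Choose $\Psi$ with $\|\partial_s\Psi-\Phi^0\|\le\eta$. By Theorem \ref{T1} for $g=0$ and Lemma \ref{A3}, there is $T$ such that
\[ \|\partial(u^0-w^\Psi)(T)\|\le2\eta,\qquad\int_T^\infty\|(\partial_t^2-\Delta)w^\Psi\|\,dt\le\eta. \]
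Choose also $s>0$ with $\|\partial(u^0-P_su^0)\|\le\eta$. This norm does not depend on $t$.

On $[0,T]$ we apply \eqref{comp} with $w=\varepsilon P_su^0$. Here $k=0$. The function $P_su^0_t$ is bounded in $L^2\cap L^\infty$, so $H=O(\varepsilon^{2+1/m})$. On $[T,\infty)$ we apply \eqref{comp} with $w=\varepsilon w^\Psi$. For small $\varepsilon$, the substitution $t=(C_1\varepsilon)^{1/m}\tau$ gives
\[ H\le C\varepsilon\int_T^\infty t^m h(C_1\varepsilon t^{-m})\,dt\le C\varepsilon^{2+1/m}I. \]
The two estimates together give
\[ \sup_{t\ge T}\|\partial(u^\varepsilon-\varepsilon w^\Psi)(t)\|\le6\eta\varepsilon+o(\varepsilon). \]
Letting $t\to\infty$, we obtain $\|\varepsilon^{-1}\Phi^\varepsilon-\Phi^0\|\le7\eta+o(1)$ as $\varepsilon\to0$. Since $\eta$ is arbitrary, the convergence follows. Finally, $\|\Phi^0\|^2=E[u^0](0)$, which gives the last assertion.
\end{proof}

\section{Appendix}

We collect three auxiliary facts. The first concerns the weight.

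\begin{lem}\label{A1}
Under \eqref{Hb}, the following hold.
\begin{enumerate}
\item[(i)] $b(t',x')\le C\big(1+|t-t'|+\big||x|-|x'|\big|\big)^\delta\,b(t,x)$.
\item[(ii)] $\Gamma_s*b(t,\cdot)\le C\,b(t,\cdot)$, uniformly in $s>0$ and $t\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{Hb}, because $(1+s')/(1+s)\le1+|s'-s|$.

For (ii), it suffices to bound the mean of $b(t,\cdot)$ over each ball $B(y,\rho)$ by $Cb(t,y)$. If $\rho\le|y|/2$, then $b(t,x)\le Cb(t,y)$ on the ball. Otherwise, the ball lies in $\{|x|<3\rho\}$. There
\[ b(t,x)\le C(3\rho/|x|)^\delta\beta(3\rho+\kappa t)\le C(\rho/|x|)^\delta\,b(t,y). \]
The mean of $(\rho/|x|)^\delta$ over $\{|x|<3\rho\}$ is bounded, since $\delta<n$.
\end{proof}

\begin{lem}\label{A2}
If $S$ is a compact operator on $L^2(\Omega)$, then
\[ \sup_{\|Y\|\le1}\frac1L\int_0^L\|Se^{-i\tau A^{1/2}}Y\|^2d\tau\to0\qquad\text{as }L\to\infty. \]
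\end{lem}

\begin{proof}
The RAGE theorem \cite[Theorem 5.8]{CFKS} gives this conclusion for any self-adjoint operator without eigenvalues in place of $A^{1/2}$. Clearly $0$ is not an eigenvalue of $A$. By Rellich's theorem \cite{Re}, a solution of $-\Delta\varphi=\lambda\varphi$ with $\lambda>0$ that is square integrable outside a ball vanishes there. Since $\varphi$ is analytic and $\Omega$ is connected, an eigenfunction would vanish identically.
\end{proof}

\begin{lem}\label{A3}
For $\Psi\in C_c^\infty(\R\times\Sp)$, put $w^\Psi=r^{-m}\Psi(t-r,\omega)$. For large $t$,
\[ \|(\partial_t^2-\Delta)w^\Psi\|\le Ct^{-2},\qquad\big\|\partial w^\Psi-r^{-m}\partial_s\Psi(t-r,\omega)(1,-\omega)\big\|\le Ct^{-1}. \]
The functions $\partial_s\Psi$ are dense in $L^2(\R\times\Sp)$. Every $\Phi\in L^2(\R\times\Sp)$ is the radiation field of a finite energy free wave in $\R^n$.
\end{lem}

\begin{proof}
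The estimates follow by differentiation, since
\[ (\partial_t^2-\Delta)w^\Psi=-r^{-m-2}(\Delta_\omega-c_n)\Psi. \]
An $L^2$ function orthogonal to all $\partial_s\Psi$ is independent of $s$, hence zero. This gives the density. By the first estimate and Duhamel's formula, $w^\Psi$ is asymptotic in energy to a free wave. This free wave has radiation field $\partial_s\Psi$ and energy $\|\partial_s\Psi\|^2$. The resulting linear isometry extends by density to all $\Phi$, and \eqref{rad} is preserved in the limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBR} J.-B. Baillon, R. E. Bruck, S. Reich, On the asymptotic behavior of nonexpansive mappings and semigroups in Banach spaces, Houston J. Math. 4 (1978), 1--9.

\bibitem{CP} W. Chen, A. Palmieri, On the threshold nature of the Dini continuity for a Glassey derivative-type nonlinearity in a critical semilinear wave equation, arXiv:2306.11478.

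\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch, B. Simon, Schr\"odinger Operators, Springer, 1987.

\bibitem{D} M. Daoulatli, Energy decay rates for solutions of the wave equations with nonlinear damping in exterior domain, J. Differential Equations 264 (2018).

\bibitem{EGR} M. R. Ebert, G. Girardi, M. Reissig, Critical regularity of nonlinearities in semilinear classical damped wave equations, Math. Ann. 378 (2020), 1311--1326; arXiv:1904.02939.

\bibitem{F} F. G. Friedlander, Radiation fields and hyperbolic scattering theory, Math. Proc. Cambridge Philos. Soc. 88 (1980), 483--515.

\bibitem{KMS} S. Katayama, A. Matsumura, H. Sunagawa, Energy decay for systems of semilinear wave equations with dissipative structure in two space dimensions, NoDEA 22 (2015), 601--628.

\bibitem{LS} J.-L. Lions, W. A. Strauss, Some non-linear evolution equations, Bull. Soc. Math. France 93 (1965), 43--96.

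\bibitem{Ma} T. Matsuyama, Asymptotics for the nonlinear dissipative wave equation, Trans. Amer. Math. Soc. 355 (2003), 865--899.

\bibitem{MM} K. Mochizuki, T. Motai, On energy decay-nondecay problems for wave equations with nonlinear dissipative term in $\R^N$, J. Math. Soc. Japan 47 (1995), 405--421.

\bibitem{MN} K. Mochizuki, H. Nakazawa, Energy decay and asymptotic behavior of solutions to the wave equations with linear dissipation, Publ. Res. Inst. Math. Sci. 32 (1996), 401--414.

\bibitem{Mo} C. S. Morawetz, The decay of solutions of the exterior initial-boundary value problem for the wave equation, Comm. Pure Appl. Math. 14 (1961), 561--568.

\bibitem{Re} F. Rellich, \"Uber das asymptotische Verhalten der L\"osungen von $\Delta u+\lambda u=0$ in unendlichen Gebieten, Jber. Deutsch. Math.-Verein. 53 (1943), 57--65.

\bibitem{Sh} K. Shao, Criteria of the existence of global solutions to semilinear wave equations with first-order derivatives on exterior domains, arXiv:2412.05544.

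\bibitem{TD} T. L. Tang, D. V. Duong, On the asymptotic profile of solutions to semilinear damped wave equations with critical nonlinearities, arXiv:2509.19835.

\bibitem{TY} G. Todorova, B. Yordanov, The energy decay problem for wave equations with nonlinear dissipative terms in $\R^n$, Indiana Univ. Math. J. 56 (2007), 389--416.

\bibitem{WZ} C. Wang, X. Zhang, Critical conditions of nonlinearities in the John problem, arXiv:2405.12761.

\bibitem{W} C. H. Wilcox, Scattering Theory for the d'Alembert Equation in Exterior Domains, Lecture Notes in Math. 442, Springer, 1975.

\end{thebibliography}

\end{document}
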